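\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}\ }
\DeclareMathOperator{\Kos}{Kos}
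\DeclareMathOperator{\Mel}{Mel}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{center}
{\Large\bf Coherent sheaves on Hopf manifolds\\[2mm]
and linear equations on elliptic curves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a subvariety of a Hopf manifold, and $R$ the ring of regular
functions on its cone. Ornea and Verbitsky proved that reflexive sheaves on
$M$ are algebraic and filtrable when $M$ is normal of dimension at least $3$.
On surfaces both statements fail. We describe all coherent sheaves on $M$, in
every dimension: a Mellin transform identifies $D^b_{coh}(M)$ with an explicit
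category of complexes over a crossed product of $R$ and $\cO(\C^*)$. We use it
to classify the irreducible vector bundles on primary Hopf surfaces of
algebraic dimension $0$. On such a surface, the category of coherent sheaves
modulo filtrable ones is equivalent to the category of algebraic linear
difference equations (for diagonal surfaces) or differential equations (for
resonant surfaces) on an elliptic curve, modulo non-singular ones. The minimal
second Chern class of a bundle is the order of the equation, and its rank is
the number of singularities.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Non-filtrable sheaves and the failure of GAGA}

A Hopf manifold is the quotient of $\C^n\backslash 0$ by an invertible
holomorphic contraction $\gamma$. Its subvarieties without isolated points have
the form $M=(X\backslash 0)/\langle\gamma\rangle$, where $X$ is a
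$\gamma$-invariant analytic subset, called the cone of $M$. In \cite{OV},
L.~Ornea and M.~Verbitsky prove a GAGA theorem in this setting. The cone is an
affine variety. If $M$ is normal and $\dim M\geq 3$, every reflexive sheaf on
$M$ comes from an algebraic sheaf on $X$. As a consequence, it is
{\bf filtrable}: it has a finite filtration with subquotients of rank $\leq1$.
For diagonal Hopf manifolds filtrability goes back to \cite{Ve}.

The proof in \cite{OV} begins by extending the sheaf over the apex of $X$. In
dimension $2$ the extension need not exist, and the conclusion is false. Hopf
surfaces carry {\bf irreducible} bundles, that is, bundles of rank $\geq2$
with no non-zero subsheaves of smaller rank \cite{BP}. Since every Hopf
manifold of dimension $\geq 2$ contains a surface, the category of all coherent
sheaves is out of reach of this method in higher dimension too.

On elliptic Hopf surfaces, non-filtrable bundles are described by spectral
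curves \cite{BH,BM}. The remaining Hopf surfaces have no non-constant
meromorphic functions and at most two curves. R.~Moraru studied bundles on the
diagonal ones in \cite{Mo}. She showed that the general stable bundle of rank
$2$ is non-filtrable, and observed that double covers, Serre's construction and
elementary modifications produce only filtrable bundles there
\cite[\S 3.2]{Mo}. To our knowledge, the classification of the non-filtrable
ones has remained open.

In this paper we describe the whole derived category of $M$, with no
assumptions on dimension, normality or reflexivity. Then we show that the
irreducible bundles on non-elliptic Hopf surfaces are algebraic objects after
all. The relevant algebraic variety is an elliptic curve, and the bundles
correspond to linear difference or differential equations on it.

\subsection{The Mellin transform and related constructions}

The flat line bundles $L_\mu$, $\mu\in\C^*$, play on $M$ the role which the
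bundles $\cO(k)$ play on a projective variety. For a coherent sheaf $F$, the
cohomology of the twists $F\otimes L_\mu$ forms a coherent complex on $\C^*$.
A regular function on $X$ of weight $\alpha$ acts on this complex, covering the
map $\mu\mapsto\alpha\mu$. We call the result the {\bf Mellin transform} of
$F$. It is an analogue of Serre's graded module, with a continuous grading.
The main work is to construct a coherent sheaf from such a module.

Several ideas used below come from elsewhere. Twisting by all flat line
bundles is the Fourier--Laplace transform of C.~Taubes \cite{Ta}. The inversion
theorem is modelled on those of Mukai, Laumon and Rothstein \cite{Mu,Lau,Ro}
and on the algebraic Mellin transform \cite{LS}; for elliptic fibrations,
twisted Fourier--Mukai transforms were used in \cite{BM,BHT}. The exchange of
rank and charge is familiar from Nahm transforms \cite{Ja,CH}, and
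$\mathcal D$-modules on an elliptic curve were related to sheaves on a ruled
surface in \cite{BN}. Commuting pairs of a $p$-difference and a $q$-difference
operator appear in the monodromy theory of elliptic difference equations, due
to I.~Krichever and E.~Rains \cite{Kr}, \cite[\S 13]{Ra}. The lattices of
Section~\ref{s:lattices} imitate the divisor of the elliptic gamma function
\cite{FV} and Deligne's pairs of lattices for an irregular connection
\cite{De}.

\subsection{Main results}

Let $R$ be the ring of regular functions on the cone $X$, and $S=\cO(\C^*)$ the
ring of holomorphic functions of $\lambda\in\C^*$. The {\bf Mellin algebra} is
the crossed product $A=R\otimes S$, with $\lambda f=(\gamma^*f)\lambda$. Let
$\Mel(X)\subset D^b(A)$ be the full subcategory of complexes $N$ such that each
$H^i(N)$ is the module of sections of a coherent sheaf on $\C^*$, and the
derived fibre $\C\Lo_RN$ at the apex vanishes.

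\begin{theorem}
The Mellin transform is an equivalence $D^b_{coh}(M)\to\Mel(X)$.
\end{theorem}

\noindent{\bf Proof:} Theorem~\ref{t:inversion}. \qed

\medskip

By Kodaira \cite{Ko}, a primary Hopf surface $H$ without an elliptic fibration
is defined by one of the contractions
\begin{equation}\label{e:normal}
\begin{aligned}
\gamma(x,y)&=(px,\,qy),&& p,q \text{ multiplicatively independent}
 &&\text{({\bf diagonal})},\\
\gamma(x,y)&=(px+y^\ell,\,qy),&& p=q^\ell,\ \ell\geq1
 &&\text{({\bf resonant})},
\end{aligned}
\end{equation}
with $0<|p|,|q|<1$. Let $E=\C^*/q^\Z$. An {\bf equation} is a
finite-dimensional vector space over the function field $\C(E)$, equipped

\begin{itemize}
\item in the diagonal case, with a bijection which is semilinear over the
translation $\varphi(\lambda)\mapsto\varphi(\lambda/p)$;
\item in the resonant case, with a connection.
\end{itemize}

\noindent An equation is {\bf elementary} if it is the generic fibre of a line
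bundle on $E$ equipped with an isomorphism to its translate, respectively with
a holomorphic connection. Let $\Eq$ be the category of equations, and $\Eq_0$
the subcategory of iterated extensions of elementary ones. Let
$\Filt(H)\subset\Coh(H)$ be the Serre subcategory of filtrable sheaves.

\begin{theorem}
For every non-elliptic primary Hopf surface $H$, there is an equivalence of
abelian categories
\[
\Coh(H)/\Filt(H)\ \simeq\ \Eq/\Eq_0.
\]
It induces a bijection between irreducible bundles $F$ on $H$, up to
meromorphic isomorphism, and irreducible non-elementary equations $D$, up to
isomorphism. The rank of $F$ is the number of singularities of $D$
(Definition~\ref{d:sing}). The minimum of $c_2$ over the bundles
meromorphically isomorphic to $F$ is $\dim D$.
\end{theorem}

\noindent{\bf Proof:} Theorem~\ref{t:gaga}. \qed

\medskip

The bundles with minimal $c_2$ are classified up to holomorphic isomorphism in
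Proposition~\ref{p:bundles}. Here is one special case of the correspondence.

\begin{theorem}
Let $H$ be a resonant Hopf surface. An irreducible local system of rank $k$ on
a punctured curve $E\backslash\Sigma$, with local monodromies $T_e$ not all
trivial, determines an irreducible bundle on $H$ of rank
$\sum_{e\in\Sigma}\rk(T_e-1)$ with $c_2=k$.
\end{theorem}

\noindent{\bf Proof:} Corollary~\ref{c:local}. \qed

\section{The Mellin algebra of a cone}

\subsection{Cones and crossed products}

We fix the following notation. Let $\gamma$ be an invertible linear contraction
of $\C^n$, $n\geq2$, and $H$ its Hopf manifold. Write $g=\gamma^*$ for the
action on functions, and $W\subset\C[z]$ for the space of linear forms. Let
$R$ be the quotient of $\C[z]=\C[z_1,\dots,z_n]$ by a proper $g$-invariant
ideal, $X\subset\C^n$ the corresponding complex space, and $\m\subset R$ the
ideal of $0$. Put $X_0=X\backslash0$ and
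\[
\pi:\ X_0\to M=X_0/\langle\gamma\rangle\subset H .
\]
The ring $R$ is the direct sum of the finite-dimensional generalized
eigenspaces $R_\alpha$ of $g$.

\begin{remark}
Every Hopf manifold embeds in a linear one, and invariant analytic subvarieties
of $\C^n$ are algebraic (\cite[Sections 5--7]{OV}, \cite{OV2}). Therefore this
setting covers all the varieties $M$ of the introduction. For the resonant
surface \eqref{e:normal}, an embedding is given by $(x,y,y^\ell)$.
\end{remark}

Let $S=\cO(\C^*)$ and $\vartheta=\lambda\frac{d}{d\lambda}$. Let $U$ be a
finite-dimensional space with an invertible operator $g$, and suppose that
$u\in U$ lies in a generalized eigenspace on which $g=\alpha e^\nu$, with $\nu$
nilpotent. For a function or a formal Laurent series $\varphi$, put
\[
\varphi(g\lambda)u:=\sum_k\frac1{k!}\,\nu^ku\otimes(\vartheta^k\varphi)(\alpha\lambda).
\]
This is the usual functional calculus. It is multiplicative in $\varphi$, and
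for $\varphi=\lambda^m$ it gives $g^mu\otimes\lambda^m$.

\begin{definition}
The {\bf Mellin algebra} is the space $A=R\otimes_\C S$, with the product for
which $R$ and $S$ are subalgebras and
\begin{equation}\label{e:commute}
\varphi\cdot f=\varphi(g\lambda)f,\qquad \varphi\in S,\ f\in R.
\end{equation}
We write $\tilde A$ for the Mellin algebra of $\C[z]$.
\end{definition}

For Laurent polynomials \eqref{e:commute} defines the crossed product
$R\rtimes\Z$, and associativity of $A$ follows by continuity. Using $g^{-1}$
instead of $g$, we can move $\varphi$ to the left. Thus $A$ is free over $R$
and over $S$ on either side, $\m^kA=A\m^k$, and $A/\m A=S$. The same formula
defines an algebra $R\otimes\K$, where $\K$ is the field of meromorphic
functions on $\C^*$. Hence $\K\otimes_SN$ is an $A$-module for every
$A$-module $N$. Modules are left modules unless stated otherwise.

If $N$ is an $S$-module, we let $\varphi\in S$ act on $U\otimes N$ as
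$\varphi(g\lambda)$. This $S$-module has a finite filtration whose quotients
are copies of $N$ twisted by dilations of $\C^*$. Let $T$ be an $S$-module of
functions or Laurent series which is stable under $\vartheta$ and dilations.
There is an isomorphism
\begin{equation}\label{e:swap}
T\otimes_S(U\otimes N)\ \cong\ U\otimes(T\otimes_SN),\qquad
t\otimes u\otimes v\mapsto t(g\lambda)u\otimes v,
\end{equation}
whose inverse is given by $t(g^{-1}\lambda)$. It is natural in $U$ and $N$, and
compatible with tensor products in $U$.

\subsection{Stein modules and Koszul complexes}

A {\bf Stein module} is the $S$-module of global sections of a coherent sheaf
on $\C^*$. We use the following standard facts. The ring $S$ is a B\'ezout
domain, so torsion-free $S$-modules are flat. A Stein module is the sum of a
free module of finite rank and a torsion module, and the latter is killed by a
non-zero function, by Weierstrass' theorem. The sheaf is recovered from the
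module $N$ as $\cO_{\C^*}\otimes_SN$. Put $\C_\mu=S/(\lambda-\mu)$. By
Nakayama's lemma, a map of complexes with bounded Stein cohomology is a
quasi-isomorphism if it becomes one after applying $\C_\mu\Lo_S$ for all
$\mu\in\C^*$.

\begin{definition}
The category $\Mel(X)$ is the full subcategory of $D^b(A)$ formed by the
complexes $N$ such that all $H^i(N)$ are Stein modules and $\C\Lo_RN=0$, where
$\C=R/\m$.
\end{definition}

Let $\Kos(N)=\Lambda^\bullet W\otimes N$ be the Koszul complex of
$z_1,\dots,z_n$ acting on $N$. By \eqref{e:commute}, it is a complex of
$S$-modules.

\begin{remark}
We have $\C\Lo_RN=0$ if and only if $\Kos(N)$ is acyclic. Indeed,
$\Kos(N)=\Kos(R)\otimes_RN$, and the cohomology modules of $\Kos(R)$ are finite
extensions of copies of $\C$. Conversely,
$\C\Lo_R\Kos(N)=\Lambda^\bullet W\otimes(\C\Lo_RN)$.
\end{remark}

The individual cohomology modules of $N\in\Mel(X)$ need not belong to
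$\Mel(X)$. The next lemma is a substitute.

\begin{lemma}\label{l:generic}
Let $N\in\Mel(X)$, and let $V^i$ be the quotient of $H^i(N)$ by its
$S$-torsion. Then $V^i$ is an $A$-module, and the complex of vector bundles on
$\C^*$ given by $\Kos(V^i)$ is exact outside a discrete set.
\end{lemma}

\begin{proof}
The torsion is the kernel of the $A$-linear map
$H^i(N)\to\K\otimes_SH^i(N)$, which gives the first assertion.

\step1 Let $V$ be an $\tilde A$-module which is a finite-dimensional
$\K$-space, and suppose that $V=\m V$. We show by induction on $n\geq0$ that
$\Kos(V)$ is acyclic. For $n=0$ we have $V=0$. Otherwise, let $y\in W$ be an
eigenvector of $g$. It acts on $V$ semilinearly, so the submodules $y^kV$ are
$\K$-subspaces and stabilize. On the stable term $y$ is bijective, hence its
Koszul complex is acyclic. Each $V_k=y^kV/y^{k+1}V$ is killed by $y$ and
satisfies $V_k=\m V_k$. The induction hypothesis, applied to the hyperplane
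$y=0$, shows that $\Kos(V_k)$ is acyclic.

\step2 By \eqref{e:swap}, $\Kos(\K\otimes_SN)=\K\otimes_S\Kos(N)$ is acyclic.
Hence the top cohomology module $V$ of $\K\otimes_SN$ satisfies $V=\m V$, and
$\Kos(V)$ is acyclic by Step~1. Truncating and repeating, we find that
$\K\otimes_S\Kos(V^i)$ is acyclic for all $i$.
\end{proof}

\section{The Mellin transform}

\subsection{The Poincar\'e bundle}

Let $L_\mu$ be the line bundle on $M$ whose sections are the functions $h$ on
$X_0$ with $\gamma^*h=\mu h$. These bundles form a line bundle $\cL$ on
$M\times\C^*$, whose sections satisfy $\gamma^*s=\lambda s$. Put
$\cP=\pr_{M*}\cL$. We write sections of $\cP$ as
$s=\sum_{m\in\Z}s_m\lambda^{-m}$. The algebra $A$ acts on $\cP$,
$\cO_M$-linearly: $S$ acts by multiplication, and $f\in R$ by
\begin{equation}\label{e:left}
f\cdot s=\sum_m f(\gamma^mz)\,s_m\lambda^{-m}=\big(s(g^{-1}\lambda)f\big)(z).
\end{equation}

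\begin{definition}
The {\bf Mellin transform} of $F\in D^b_{coh}(M)$ is
\[
\Phi(F)=\RG(M,\cP\otimes_{\cO_M}F)\in D^b(A).
\]
\end{definition}

\begin{proposition}\label{p:Phi}
The sheaf $\cP$ is flat over $\cO_M$, and $\Phi(F)\in\Mel(X)$. Evaluation at
$\lambda=\mu$ gives an isomorphism
\begin{equation}\label{e:fibre}
\C_\mu\Lo_S\Phi(F)\cong\RG(M,L_\mu\otimes F).
\end{equation}
\end{proposition}

\begin{proof}
By Cartan's theorem B, the functor $F\mapsto\pr_{M*}(\cL\otimes\pr_M^*F)$ is
exact on coherent sheaves over open subsets of $M$, and the higher direct
images vanish. Using local presentations, we identify it with $\cP\otimes F$.
So $\cP$ is flat, and
\begin{equation}\label{e:product}
\Phi(F)=\RG(M\times\C^*,\cL\otimes\pr_M^*F).
\end{equation}
By Grauert's direct image theorem, the cohomology modules of $\Phi(F)$ are
Stein. The exact sequence
$0\to\cP\xrightarrow{\lambda-\mu}\cP\to L_\mu\to0$ gives \eqref{e:fibre}.

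It remains to see that $\Kos(\cP)$ is locally contractible as a complex of
$\cO_M$-modules. On the $m$-th coefficient, its differential is the contraction
with the vector $\gamma^mz$. Choose $w\in W$ with $w(z)\neq0$ near a given
point. Exterior multiplication by $g^{-m}w/w(z)$ is a contracting homotopy. It
preserves $\cP$, because its norm grows at most exponentially in $m$.
\end{proof}

\begin{lemma}\label{l:span}
Let $G\in D^b_{coh}(M)$ satisfy $\RG(M,L_\mu\otimes G)=0$ for all $\mu$. Then
$G=0$.
\end{lemma}

\begin{proof}
We may assume $M=H$, and use induction on $n\geq 0$, the case $n=0$ being
empty. Let $y\in W$ be an eigenvector, $gy=\alpha y$. The hypersurface
$H'=\{y=0\}$ is a linear Hopf manifold with ideal sheaf $L_{1/\alpha}$. Hence
the derived restriction of $G$ to $H'$ satisfies the assumption, and vanishes.
So the support of $G$ does not meet $H'$.

The function $y$ defines a map $\phi:\;H\backslash H'\to\C^*/\alpha^\Z$ whose
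fibres are affine spaces. It is finite on the compact analytic set
$\operatorname{Supp}G$. Thus $\mathbf R\phi_*G$ is a coherent complex on an
elliptic curve, and it is non-zero unless $G=0$. Every line bundle of degree
$0$ on this curve pulls back to some $L_\mu$. Therefore the Fourier--Mukai
transform of $\mathbf R\phi_*G$ vanishes, and $\mathbf R\phi_*G=0$ by
\cite{Mu}.
\end{proof}

\subsection{Tempered functions and the inverse transform}

For a complex space $Y$, let $\cT_Y$ be the sheaf of formal series
$t=\sum_{m\in\Z}t_m\lambda^m$, $t_m\in\cO_Y$, such that the part $t_+$ with
$m\geq0$ converges near $Y\times\{0\}$, and the part $t_-$ with $m<0$ converges
near $Y\times\{\infty\}$. In other words, locally the coefficients grow at most
exponentially. This sheaf is flat over $\cO_Y$, and is a module over $S$. A
holomorphic map $z:\;Y\to X_0$ makes it a sheaf of right $A$-modules, with
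\[
t\cdot f=\sum_mf(\gamma^mz)\,t_m\lambda^m .
\]

\begin{definition}
Let $\cT\subset\pi_*\cT_{X_0}$ be the sheaf on $M$ defined by
$\gamma^*t=\lambda^{-1}t$. The {\bf inverse Mellin transform} of $N\in D^b(A)$
is
\[
\Psi(N)=\cT\Lo_AN\in D^-(\cO_M).
\]
\end{definition}

A local section of $\pi$ identifies $\cT$ with $\cT_{X_0}$. The formula
$\langle t,s\rangle=\sum t_ms_m$ defines a pairing
$\cT\otimes_A\cP\to\cO_M$.

The following claim reduces statements about $X$ to statements about $\C^n$.

\begin{claim}\label{c:ambient}
Let $z:\;Y\to\C^n\backslash0$ be a submersion of complex manifolds, and
$Y_X=z^{-1}(X)$. Then
$\cT_Y\Lo_{\tilde A}A=\cT_Y\Lo_{\C[z]}R=\cT_{Y_X}$. In particular,
$\cT_{Y_X}\Lo_AN=\cT_Y\Lo_{\tilde A}N$ for $N\in D^b(A)$.
\end{claim}

\begin{proof}
Since $g$ is locally finite, $R$ has a $g$-equivariant free resolution
$\C[z]\otimes U_\bullet$ with finite-dimensional $U_i$ and $U_0=\C$. The
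automorphism $t_m\lambda^m\otimes u\mapsto t_m\lambda^m\otimes g^mu$ of
$\cT_Y\otimes U_i$ transforms the differential defined by the right action of
$\C[z]$ into the one defined by $\C[z]\to\cO_Y$. Since $\cT_Y$ is flat over
$\cO_Y$, and $\cO_Y$ over $\C[z]$, the result is a resolution of
$\cT_Y\otimes_{\cO_Y}\cO_{Y_X}=\cT_{Y_X}$.
\end{proof}

Sections of $L_\mu\otimes\cT$ are the series with
$\gamma^*t=\mu\lambda^{-1}t$. One of them is
\[
\delta_\mu=\sum_m\mu^{-m}\lambda^m .
\]
It is killed by $\lambda-\mu$, and so defines a map of right $A$-modules
$\C_\mu\otimes_SA\to H^0(M,L_\mu\otimes\cT)$.

\begin{proposition}\label{p:tempered}
For $N\in\Mel(X)$, the section $\delta_\mu$ induces an isomorphism
\begin{equation}\label{e:delta}
\C_\mu\Lo_SN\ \cong\ \RG(M,L_\mu\otimes\Psi(N)).
\end{equation}
\end{proposition}

\begin{proof}
As a right $R$-module, $\C_\mu\otimes_SA=R$. Replacing $t_m$ by $\mu^mt_m$
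identifies $L_\mu\otimes\cT$ with $\cT$, $R$-linearly, and takes $\delta_\mu$
to $\delta_1$. In Steps 1 and 2 we show that the cone of $R\to\RG(M,\cT)$ has
$\m$-power torsion cohomology. By Claim~\ref{c:ambient}, this cone is obtained
from the one for $M=H$ by applying $\Lo_{\C[z]}R$. So we may assume there that
$M=H$.

\step1 A section of $\cT$ is determined by $t_0$, since
$t_m=(\gamma^*)^mt_0$. This identifies $\cT$ with the subsheaf of $\pi_*\cO$
formed by the functions which, locally on $H$, are $O(|z|^k+|z|^{-k})$ for some
$k$. Consider smooth $(0,\bullet)$-forms such that each of their derivatives
satisfies a bound of this kind. They form a complex of fine sheaves on $H$. It
resolves $\cT$: on a small polydisc, apply one and the same
Dolbeault--Grothendieck homotopy operator to all the forms
$(\gamma^*)^m\omega$. The global sections of this resolution do not depend on
$\gamma$. Thus, to compute the $\C[z]$-modules $H^i(H,\cT)$, we may take
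$\gamma=\frac12\operatorname{Id}$.

\step2 Let $\phi:\;H\to\C P^{n-1}$ be the projection. The stalks of
$\mathbf R\phi_*\cT$ are computed by the operator $\partial/\partial\bar\tau$
on functions $h(u,\tau)$ which are holomorphic in the base variable $u$, and
smooth of power growth in $\tau\in\C^*$. This operator is surjective: split $h$
into parts supported near $0$ and near $\infty$, and apply the Cauchy transform
conjugated by a large power of $\tau^{\pm1}$. Its kernel consists of Laurent
polynomials in $\tau$. Hence $\mathbf R\phi_*\cT=\bigoplus_{k\in\Z}\cO(k)$. It
follows that $H^0(H,\cT)=\C[z]$, and the higher cohomology is $\m$-power
torsion.

\step3 Let $J$ be a right $A$-module which is $\m$-power torsion. It is
exhausted by the submodules killed by $\m^k$, and their successive quotients
are modules over $A/\m A=S$. Since $S\Lo_AN=\C\Lo_RN=0$, we get $J\Lo_AN=0$.
Therefore
\[
\C_\mu\Lo_SN=(\C_\mu\otimes_SA)\Lo_AN\cong\RG(M,L_\mu\otimes\cT)\Lo_AN .
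\]
As $M$ is compact and finite-dimensional, $\RG$ commutes with $\Lo_AN$.
\end{proof}

\section{The finiteness theorem}

The main result of this section is the following theorem.

\begin{theorem}\label{t:finite}
Let $N\in\Mel(\C^n)$, and let $z:\;Y\to\C^n\backslash0$ be a holomorphic map
from a complex manifold. Then $\cT_Y\Lo_{\tilde A}N$ has bounded coherent
cohomology, and the natural map
\[
\pr_Y^*\big(\cT_Y\Lo_{\tilde A}N\big)\to\cT_{Y\times\C^*}\Lo_{\tilde A}N
\]
is an isomorphism.
\end{theorem}

We write the tensor product as a Koszul complex and replace $\C^*$ by a compact
annulus. The condition at the apex takes care of one boundary circle, and the
condition $z\neq0$ takes care of the other. Montel's theorem then gives
finiteness, as in the Cartan--Serre argument.

\subsection{The Koszul model and its truncations}

For an $\tilde A$-module $N$, use \eqref{e:swap} to define
\begin{equation}\label{e:C}
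C^{-j}(N)=\cT_Y\otimes_S(\Lambda^jW\otimes N)\ \cong\
\Lambda^jW\otimes(\cT_Y\otimes_SN).
\end{equation}
Let $d'$ be the differential on the left side induced from $\Kos(N)$, and $d''$
the contraction with $z$ on the right side. By the naturality of
\eqref{e:swap}, on the right side $d'$ is the Koszul differential of commuting
$\cO_Y$-linear operators $Z_1,\dots,Z_n$ on $\cT_Y\otimes_SN$. Thus $d=d'-d''$
is the Koszul differential of the operators $Z_i-z_i$.

\begin{claim}\label{c:model}
If $N$ is a bounded above complex of free $\tilde A$-modules, the total complex
$C(N)$ is quasi-isomorphic to $\cT_Y\otimes_{\tilde A}N$, naturally in $Y$.
\end{claim}

\begin{proof}
Moving the powers of $\lambda$ to the right, we identify
$\cT_Y\otimes_S\tilde A$ with $\C[Z]\otimes\cT_Y$, where $Z_i$ acts by
multiplication on the first factor. Hence $C(\tilde A)$ is a resolution of
$\cT_Y$, with augmentation $Z\mapsto z$. Since
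$\lambda^mf=(g^mf)\lambda^m$, the augmentation is a map of right
$\tilde A$-modules.
\end{proof}

For $a,b>0$, let $\cT(a,b)\subset\cT_Y$ be the $S$-submodule of series such that
$t_+$ converges near $\{|\lambda|\leq a\}$ and $t_-$ converges near
$\{|\lambda|\geq b\}$. If $b\leq a$, it is the sheaf of germs of holomorphic
functions along the closed annulus $b\leq|\lambda|\leq a$, with parameters in
$Y$. Let $\Lambda^j_\beta\subset\Lambda^jW$ be the generalized eigenspaces of
$g$. For $N$ flat over $S$, consider the following subsheaf of \eqref{e:C}:
\begin{equation}\label{e:Cab}
\begin{aligned}
C_{a,b}^{-j}(N)&=\bigoplus_\beta\cT(a,|\beta|b)\otimes_S(\Lambda^j_\beta\otimes N)\\
&\cong\bigoplus_\beta\Lambda^j_\beta\otimes\big(\cT(a/|\beta|,b)\otimes_SN\big).
\end{aligned}
\end{equation}
Let $\rho<1$ be the spectral radius of $\gamma$. Both differentials divide
$\beta$ by an eigenvalue of $\gamma$. Using the first description for $d'$ and
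the second for $d''$, we obtain
\[
d'C_{a,b}\subset C_{a,\rho b},\qquad d''C_{a,b}\subset C_{a/\rho,b}.
\]
So $C_{a,b}$ is a subcomplex. For $a<a'\leq a/\rho$ and $\rho b\leq b'<b$, only
one differential survives on each of the quotients
\begin{equation}\label{e:quot}
\begin{aligned}
C_{a,b}/C_{a',b}&=\big(Q_+\otimes_S\Kos(N),\ d'\big),\\
C_{a,b}/C_{a,b'}&=\big(\Lambda^\bullet W\otimes(Q_-\otimes_SN),\ -d''\big).
\end{aligned}
\end{equation}
Here $Q_+=\cT(a,\cdot)/\cT(a',\cdot)$ and $Q_-=\cT(\cdot,b)/\cT(\cdot,b')$ do
not depend on the omitted radius. The second complex is locally contractible,
since $z\neq0$.

\begin{lemma}\label{l:annulus}
Let $N\in\Mel(\C^n)$ be represented by a bounded above complex of free
$\tilde A$-modules. Then $C_{a,b}(N)\to C(N)$ is a quasi-isomorphism for all
$a,b$.
\end{lemma}

\begin{proof}
The complex $\Kos(N)$ is acyclic, bounded above and termwise flat over $S$.
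Hence both complexes \eqref{e:quot} are acyclic. It remains to note that $C(N)$
is the union of $C_{a,b}(N)$ as $a\to0$, $b\to\infty$.
\end{proof}

\subsection{Proof of the finiteness theorem}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
\step1 By Lemma~\ref{l:generic}, we can choose $a$ such that all the complexes
$\Kos(V^i)$ are exact on the circle $|\lambda|=a$. Put $b=a$. Applied to free
resolutions, $C_{a,b}$ is an exact functor on $D^b(\tilde A)$. Call an object
{\bf good} if its image has bounded coherent cohomology and commutes with the
base change $Y\times\C^*\to Y$. Good objects form a triangulated subcategory.
By Claim~\ref{c:model} and Lemma~\ref{l:annulus}, we have to show that $N$ is
good. It suffices to do so for the torsion submodules of $H^i(N)$ and for the
modules $V^i$.

\step2 Let $J$ be a torsion Stein module and $c\leq a$. Then $J=J_1\oplus J_2$,
where $J_1$ is finite-dimensional and supported in the annulus
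$c\leq|\lambda|\leq a$, and $J_2$ is killed by a function without zeros there.
Hence $\cT(a,c)\Lo_SJ=\cO_Y\otimes J_1$. Filtering \eqref{e:Cab} by $j$, and
filtering $\Lambda^j_\beta$ by a $g$-invariant flag, we see that the torsion of
$H^i(N)$ is good.

\step3 Let $V=V^i$. It is free of finite rank over $S$, so no resolution is
needed; write $C_{a,b}$ for $C_{a,b}(V)$. Choose $a<a'\leq a/\rho$ such that
$\Kos(V)$ is exact on $a\leq|\lambda|\leq a'$, and put $b'=\rho b$. Near this
annulus, $\Kos(V)$ has a holomorphic contracting homotopy $\kappa$. Working
locally on $Y$, choose $w\in W$ with $w(z)$ invertible. Fix $S$-bases of $V$
and of all $\Lambda^j_\beta\otimes V$. Define operators on $C_{a,b}$, using the
first and the second description in \eqref{e:Cab} respectively, by
\[
h'(t)=(\kappa\,t_+)_+,\qquad
h''(u\otimes t)=-\frac{w\wedge u}{w(z)}\otimes t_- .
\]
Here $t$ is a column of series, and $\kappa t_+$ is expanded on the circle
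$|\lambda|=a$.

The operator $h'$ takes values in $C_{a,b'}$ and preserves $C_{a',b}$. The
formula $\varphi\cdot t=(\varphi t_+)_+$ makes $Q_+$ a module over the
functions holomorphic near $a\leq|\lambda|\leq a'$. So $h'$ induces a
contracting homotopy on the first complex in \eqref{e:quot}, and zero on the
second. Likewise, $h''$ takes values in $C_{a',b}$, preserves $C_{a,b'}$, and
induces a contracting homotopy on the second complex. The quotient
$C_{a,b}/C_{a',b'}$ is the direct sum of these two complexes. Therefore, with
$h=h'+h''$, the chain map
\[
K=1-dh-hd
\]
takes $C_{a,b}$ to $C_{a',b'}$.

\step4 Let $\mathbf C$ be the space of germs of holomorphic vector functions
along the annuli $|\beta|b\leq|\lambda|\leq a$, summed over $j$ and $\beta$. It
is a union of Banach spaces of bounded functions on larger annuli, and
$C_{a,b}$ is the sheaf of maps $Y\to\mathbf C$ which are locally holomorphic
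with values in one of them. Let $B\subset\mathbf C$ be the Banach space
corresponding to the annuli $|\beta|b'<|\lambda|<a'$.

By construction, $K=\sum c_kK_k$ is a finite sum, where $c_k\in\cO_Y$, and each
$K_k$ maps every one of these Banach spaces continuously to another. Taking the
$c_k$ linearly independent, we deduce from Step~3 that
$K_k(\mathbf C)\subset B$. By the closed graph theorem, $K_k$ maps each of the
Banach spaces continuously to $B$. By Montel's theorem, $K|_B$ is a holomorphic
family of compact operators on $B$.

Shrinking $Y$, choose a small circle around $1$ which does not meet their
spectra. For $\zeta$ on this circle, $\zeta-K$ is invertible on $C_{a,b}$, with
inverse $\zeta^{-1}\big(1+(\zeta-K|_B)^{-1}K\big)$. The Riesz projector
\[
\Pi=\frac1{2\pi\sqrt{-1}}\oint(\zeta-K)^{-1}d\zeta
\]
commutes with $d$. Its image is the image of the Riesz projector of $K|_B$,
hence is a finite complex of vector bundles of finite rank on $Y$. On
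$\ker\Pi$, the operator $1-K$ is invertible, by the same formula with
$\zeta=1$. Since $1-K$ is homotopic to zero, $\ker\Pi$ is acyclic. The same
operators give the corresponding decomposition over $Y\times\C^*$. Thus $V$ is
good.
\end{proof}

\section{The inversion theorem}

\begin{theorem}\label{t:inversion}
The functors $\Phi$ and $\Psi$ are mutually inverse equivalences between
$D^b_{coh}(M)$ and $\Mel(X)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:Phi}, Theorem~\ref{t:finite} and Claim~\ref{c:ambient},
the functors act between these categories.

\step1 The pairing of $\cT$ with $\cP$ gives a natural map
\[
\varepsilon:\ \Psi\Phi(F)=\cT\Lo_A\RG(M,\cP\otimes F)\to F.
\]
Consider the composition
\[
\C_\mu\Lo_S\Phi(F)\xrightarrow{\ \delta_\mu\ }
\RG(M,L_\mu\otimes\Psi\Phi(F))\xrightarrow{\ \varepsilon\ }
\RG(M,L_\mu\otimes F).
\]
It is induced by $s\mapsto\langle\delta_\mu,s\rangle=\sum s_m\mu^{-m}$, so it is
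the isomorphism \eqref{e:fibre}. The first arrow is the isomorphism
\eqref{e:delta}. By Lemma~\ref{l:span}, the cone of $\varepsilon$ vanishes.

\step2 To construct a map $N\to\Phi\Psi(N)$, we work on $M\times\C^*$, with
coordinate $\mu$ on the second factor. Let $\cE$ be the sheaf of series
$e\in\cT_{X_0\times\C^*}$ with $\gamma^*e=\mu\lambda^{-1}e$. It is a sheaf of
right $A$-modules, and there is a natural map $\cL\otimes\pr_M^*\cT\to\cE$.

Both sheaves also carry a left action of $A$, in the following sense. The ring
$S$ acts by functions of $\mu$. As in \eqref{e:left}, an element
$f\in R_\alpha$ takes a section $e$ over $U\times\Omega$ to the section
$(e(g^{-1}\mu)f)(z)$ over $U\times\alpha\Omega$. This action commutes with the
right action and with the map above. The Godement resolution is functorial for
additive maps of sheaves covering a homeomorphism. So $\RG$ of a complex of
such sheaves is an object of $D(A)$. Since the cohomological dimension is
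finite, we can truncate the resolution, and apply this to bounded above
complexes.

The series $\delta=\sum\mu^{-m}\lambda^m$ is a global section of $\cE$. We have
\[
\varphi(\mu)\delta=\delta\varphi(\lambda),\qquad
f\cdot\delta=\sum f(\gamma^mz)\mu^{-m}\lambda^m=\delta\cdot f
\]
for $\varphi\in S$ and $f\in R$. Represent $N\in\Mel(X)$ by a bounded above
complex of free $A$-modules. Then $v\mapsto\delta\otimes v$ is $A$-linear, and
we obtain maps in $D(A)$
\[
N\to\RG(M\times\C^*,\cE\otimes_AN)\leftarrow
\RG\big(M\times\C^*,\cL\otimes\pr_M^*\Psi(N)\big)\leftarrow\Phi\Psi(N).
\]
The second is an isomorphism by the base change assertion of
Theorem~\ref{t:finite}, together with Claim~\ref{c:ambient}. The third is the
isomorphism \eqref{e:product}. This gives a natural map
$\eta:\;N\to\Phi\Psi(N)$.

\step3 Multiplication by $\mu-\mu_0$ is injective on $\cE$, with cokernel
$L_{\mu_0}\otimes\cT$, and $\delta$ maps to $\delta_{\mu_0}$. Hence
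$\C_{\mu_0}\Lo_S\eta$ is the isomorphism \eqref{e:delta}. Both $N$ and
$\Phi\Psi(N)$ have bounded Stein cohomology, so $\eta$ is an isomorphism.
\end{proof}

\section{Exact lattices in difference and differential equations}
\label{s:lattices}

From now on, $\gamma$ is one of the contractions \eqref{e:normal}, $H$ is its
Hopf surface, $R=\C[x,y]$ and $E=\C^*/q^\Z$. Put $f=xy$ in the diagonal case,
and $f=y$ in the resonant case. The relations in $A$ are
\begin{equation}\label{e:rel}
\begin{aligned}
y\varphi&=\varphi(\lambda/q)\,y,\\
x\varphi&=\varphi(\lambda/p)\,x&&\text{(diagonal)},\\
x\varphi&=\varphi(\lambda/p)\,x-p^{-1}(\vartheta\varphi)(\lambda/p)\,y^\ell
&&\text{(resonant)}.
\end{aligned}
\end{equation}

\subsection{Descent to the elliptic curve}

\begin{definition}
A {\bf generic module} is an $A$-module $V$ which is a finite-dimensional
$\K$-space, and on which $f$ is bijective. An {\bf exact lattice} in $V$ is an
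$A$-submodule $N$, free of finite rank over $S$, which spans $V$ and belongs to
$\Mel(\C^2)$. Since $y$ is injective on $N$, the last condition means that $x$
is bijective on $N/yN$.
\end{definition}

For a generic module $V$, the space $D=\ker(y-1)$ is a vector space over
$\C(E)$. In the diagonal case, $x$ is a semilinear bijection of $D$. In the
resonant case, \eqref{e:rel} shows that
\[
\nabla=-p\,x\,y^{-\ell}
\]
satisfies $[\nabla,\varphi]=\vartheta\varphi$. So $\nabla$ is a connection on
$D$ along the invariant vector field $\vartheta$. In both cases $D$ is an
equation.

For $z\in\C^2\backslash0$, the Mellin transform of the skyscraper sheaf at
$\pi(z)$ is the fibre $\cP_z$. It is free of rank $1$ over $S$.

\begin{lemma}\label{l:descent}
The functor $V\mapsto D$ is an equivalence between generic modules and
equations. If $f(z)\neq0$, then $f$ is bijective on $\cP_z$, and the equations
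corresponding to these modules $\K\otimes_S\cP_z$ are exactly the elementary
ones.
\end{lemma}

\begin{proof}
We have $V=\K\otimes_{\C(E)}D$, by Praagman's argument \cite{Pr}. Indeed, choose
a circle on which the matrix of $y$ is holomorphic and invertible, and use it
to glue a vector bundle on $E$. A meromorphic frame of this bundle extends to
$\C^*$ by the equation $yv=v$. Conversely, for any equation $D$, the formulas
above define commuting operators $x,y$ on $\K\otimes_{\C(E)}D$ satisfying
\eqref{e:rel}.

For $z=(a,b)$, the generator of $\cP_z=S$ satisfies $x\cdot1=a$, $y\cdot1=b$.
Thus $D$ consists of the functions with $\varphi(q\lambda)=b\varphi(\lambda)$,
that is, of the meromorphic sections of an arbitrary line bundle of degree $0$.
In the diagonal case $x\varphi=a\varphi(\lambda/p)$, and in the resonant case
$\nabla=\vartheta-pab^{-\ell}$. As $a$ varies, we get all isomorphisms with the
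translate, respectively all holomorphic connections. Line bundles of non-zero
degree admit neither structure, since in the diagonal case $p\in E$ has
infinite order.
\end{proof}

\begin{definition}\label{d:sing}
The {\bf number of singularities} of an equation $D$ is defined as follows. In
the resonant case,
\[
\sing D=\sum_{e\in E}\big(\dim D+\operatorname{irr}_eD-h_e\big),
\]
where $\operatorname{irr}_e$ is the irregularity at $e$, and $h_e$ is the
dimension of the space of horizontal formal Laurent series.

In the diagonal case, a basis of $D$ spans a lattice over each local ring of
$E$. For an orbit $\{p^ie\}\subset E$, transport the lattice at $p^ie$ to $e$
by $x^{-i}$. The result is a fixed lattice $L_+$ for $i\gg0$, and a fixed
lattice $L_-$ for $i\ll0$; neither depends on the basis. Put
\[
\sing D=\sum_{\text{orbits}}\dim_\C\,(L_++L_-)/L_+ .
\]
\end{definition}

\begin{proposition}\label{p:lattices}
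Let $V,V'$ be generic modules, and $D$ the equation of $V$.
\begin{description}
\item[(i)] The module $V$ contains an exact lattice.
\item[(ii)] For exact lattices $N\subset V$, $N'\subset V'$ and any morphism
$\psi:\;V\to V'$, there exists $c$ such that $f^c\psi(N)\subset N'$.
\item[(iii)] For any exact lattice $N\subset V$, the length of $N/yN$ over a
fundamental domain of $p^\Z$ in $\C^*$ is $\sing D$.
\end{description}
\end{proposition}

We prove it in the next two subsections. For $\mu\in\C^*$, let $V_\mu$ be the
extension of $V$ to the field of meromorphic germs at $\mu$. Fix a basis of
$D$, and call its $\cO_\mu$-span the {\bf standard lattice}. Vector bundles on
$\C^*$ are trivial. Hence a free $S$-module $N$ of finite rank spanning $V$ is
the same as a family of $\cO_\mu$-lattices $N_\mu\subset V_\mu$ which are
standard outside a closed discrete set. In these terms,
$N/yN=\prod_\mu N_\mu/yN_{\mu/q}$.

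\subsection{The diagonal case}

\begin{proof}[Proof of Proposition~\ref{p:lattices} for diagonal $\gamma$]
\step1 On each orbit of $p^\Z q^\Z\cong\Z^2$ in $\C^*$, choose a point $\mu$, and
put $L_{i,j}=x^{-i}y^{-j}N_{p^iq^j\mu}\subset V_\mu$. The module $N$ is stable
under $x$ and $y$ if and only if $L_{i,j}$ increases with $i$ and $j$. It is
exact if and only if, moreover, all the maps
$L_{i,j}/L_{i,j-1}\to L_{i+1,j}/L_{i+1,j-1}$ are bijective. Equivalently, for
$i\leq i'$ and $j\leq j'$,
\begin{equation}\label{e:square}
L_{i',j'}=L_{i',j}+L_{i,j'},\qquad L_{i,j}=L_{i',j}\cap L_{i,j'}.
\end{equation}

\step2 The operator $y$ identifies the standard lattices, and so does $x$ outside
the preimage of a finite subset of $E$. On the orbits which miss this preimage,
take the standard lattices. On each of the finitely many others, the standard
lattice in position $(i,j)$ is $L_+$ for $i>i_0$ and $L_-$ for $i<-i_0$, for
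some $i_0$. Define $L_{i,j}$ by the table
\[
\begin{array}{c|cc}
 & i<0 & i\geq0\\ \hline
j\geq0 & L_- & L_++L_-\\
j<0 & L_+\cap L_- & L_+
\end{array}
\]
This family satisfies \eqref{e:square}. It is standard unless $|i|\leq i_0$, or
$i,j\geq0$, or $i,j<0$. Since $|p|,|q|<1$, the corresponding points $p^iq^j\mu$
form a closed discrete subset of $\C^*$. This proves (i).

\step3 Let $N$ be any exact lattice. The support of $N/yN$ is discrete and
$p$-invariant, so it is a finite union of $p^\Z$-orbits. Symmetrically, the
support of $N/xN$ is a finite union of $q^\Z$-orbits. The same holds for $N'$.
Therefore the families $L_{i,j}$ and $L'_{i,j}$ are constant on all but
finitely many orbits. On the remaining ones, they are constant on each of the
four corners $\pm i\geq c$, $\pm j\geq c$, for some $c$.

The map $\psi$ takes $N_\mu$ to $N'_\mu$ outside a closed discrete set. Each of
the two corners where $i$ and $j$ have opposite signs contains infinitely many
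points in a compact annulus. Hence $\psi(L_{i,j})\subset L'_{i,j}$ on these two
corners, and by \eqref{e:square} on all four. For every $(i,j)$ there is a
point $(i',j')$ in a corner with $0\leq i'-i,\,j'-j\leq2c$. Thus
$\psi(L_{i,j})\subset L'_{i+2c,j+2c}$, which is (ii).

Taking $\psi=\operatorname{Id}$, we see that all exact lattices agree on the
corners with the one from Step~2. For a fixed $i\gg0$ this gives
$\sum_j\dim L_{i,j}/L_{i,j-1}=\dim(L_++L_-)/L_+$, which is (iii).
\end{proof}

\subsection{The resonant case}

\begin{proof}[Proof of Proposition~\ref{p:lattices} for resonant $\gamma$]
\step1 Over each $e\in E$ choose $\mu\in\C^*$, and put
$L_j=y^{-j}N_{q^j\mu}\subset V_\mu$. In the coordinate $t=\log(\lambda/\mu)$ we
have $\vartheta=d/dt$. The module $N$ is an exact lattice if and only if each
chain $L_j$ is increasing, $\nabla L_j\subset L_{j+\ell}$, and
\begin{equation}\label{e:chain}
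\nabla:\ L_j/L_{j-1}\to L_{j+\ell}/L_{j+\ell-1}\quad\text{is bijective for all }j.
\end{equation}
Call the dimension of $L_{j+\ell}/L_j$ the {\bf width} of the chain.

At the points where the matrix of $\nabla$ is holomorphic, take the constant
standard chain. Finitely many points $e$ remain, and their preimage in $\C^*$
is discrete. To prove (i), it suffices to construct a chain at each of them. We
may assume $\ell=1$, passing afterwards to $L_{\lfloor j/\ell\rfloor}$. We may
also work over $\C[[t]]$, since this does not change the set of lattices or
their quotients.

\step2 By the Levelt--Turrittin theorem \cite[Chapter 3]{PS}, a formal connection
is a direct sum of pieces of the following two kinds. Let $k$ be the dimension
of a piece.

The first kind has a single slope $s\geq0$ and no horizontal sections. If
$s=0$, the matrix of $t\nabla$ in some basis is constant, with no integer
eigenvalues. If $s>0$, then after a ramified extension it is $t^{-s}$ times an
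invertible matrix of power series. Let $\operatorname{ord}v$ be the least order
of the coordinates of $v$ in this basis. In both cases $\nabla$ is bijective
(this descends from the extension by Galois invariance), and
$\operatorname{ord}\nabla v=\operatorname{ord}v-1-s$. The lattices
$L_j=\{\operatorname{ord}v\geq-j(1+s)\}$ satisfy $\nabla L_j=L_{j+1}$, which
gives \eqref{e:chain}. If $js\in\Z$, then $L_j=t^{-j(1+s)}L_0$. So the width is
$k(1+s)$.

The second kind has a basis $v_0,\dots,v_{k-1}$ with $t\nabla v_i=v_{i-1}$,
where $v_{-1}=0$. Give $t^mv_i$ the weight $-m$, with two exceptions: the weight
is $-\infty$ if $i=0$ and $m\geq0$, and $+\infty$ if $i=k-1$ and $m<0$. Let
$L_j$ be the closed span of the vectors of weight $\leq j$. It is a lattice,
and \eqref{e:chain} follows from $\nabla(t^mv_i)=t^{m-1}(mv_i+v_{i-1})$. The
width is $k-1$.

This proves (i). The total width at $e$ is
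$\dim D+\operatorname{irr}_eD-h_e$.

\step3 Let $L_j$, $L_j'$ be the chains of $N,N'$ at a point $e$. The union
$L'_\infty=\bigcup L'_j$ is $\nabla$-stable. The images of $\psi(L_j)$ in
$V'_\mu/L'_\infty$ are finite-dimensional, so they stabilize as $j\to-\infty$.
The stable image is preserved by $t$ and $\nabla$. Taking the trace of
$[\nabla,t]=1$, we see that it is zero. Hence there is $c\geq0$ such that
\begin{equation}\label{e:incl}
\psi(L_j)\subset L'_{j+c}
\end{equation}
for $\ell$ consecutive values of $j$. Since $L_j=L_{j-1}+\nabla L_{j-\ell}$,
the inclusion holds for all larger $j$.

Suppose that \eqref{e:incl} holds for all indices $\geq j$, and let
$v\in L_{j-1}$. Then $\psi v\in L'_{j+c}$ and
$\nabla\psi v\in L'_{j+c+\ell-1}$. By \eqref{e:chain},
$\psi v\in L'_{j+c-1}$. So \eqref{e:incl} holds for all $j$.

The supports of $N/yN$ and $N'/yN'$ are discrete and $p$-invariant. Hence the
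chains are constant for all but finitely many $e$, and $c$ can be chosen
independently of $e$. This is (ii). Applying \eqref{e:incl} to
$\psi=\operatorname{Id}$ in both directions, we find that the width
$\ell\lim_{j\to\infty}j^{-1}\dim L_j/L_0$ is the same for all exact lattices.
Now (iii) follows from Step~2.
\end{proof}

\section{Vector bundles on non-elliptic Hopf surfaces}

We use the following classical facts (\cite{Ko}, \cite[V.18]{BHPV}). The only
curves on $H$ are the components of $C=\{f=0\}$. They are disjoint elliptic
curves, and $\{y=0\}$ is $\C^*/p^\Z$. Every line bundle on $H$ is some $L_\mu$,
and $H^2(H,\Z)=0$. In particular, a vector bundle $F$ has degree $0$ on each
curve, and $\chi(F)=-c_2(F)$.

\subsection{Bundles and exact lattices}

Let $\mathcal C$ be an abelian category whose objects have finite length, and
$\mathcal C_0$ a Serre subcategory. Call an object {\bf trim} if it has no
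non-zero subobjects or quotients in $\mathcal C_0$.

\begin{remark}\label{r:trim}
The full subcategory of trim objects is equivalent to
$\mathcal C/\mathcal C_0$. Indeed, by the definition of the quotient, morphisms
between trim objects do not change. Any object becomes trim if we pass to the
smallest subobject with quotient in $\mathcal C_0$, and then divide by the
largest subobject in $\mathcal C_0$. The simple objects of the quotient
correspond to the simple objects of $\mathcal C$ outside $\mathcal C_0$.
\end{remark}

We apply this to $\Eq_0\subset\Eq$, and to the filtrable sheaves inside the
category $\mathcal C$ of coherent sheaves on $H$ modulo torsion sheaves. Every
object of $\mathcal C$ is represented by a vector bundle, namely its double
dual. By Hartogs' theorem, the morphisms are the meromorphic maps,
\begin{equation}\label{e:mero}
\Hom_{\mathcal C}(F,F')=\bigcup_k\Hom(F(-kC),F').
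\end{equation}
So a bundle $F$ is trim if and only if $\Hom(L_\mu,F)=\Hom(F,L_\mu)=0$ for all
$\mu$. Irreducible bundles are trim.

\begin{definition}
A vector bundle on $H$ is {\bf minimal} if it is trim, and its restriction to
each component of $C$ is semistable.
\end{definition}

\begin{proposition}\label{p:bundles}
The functor $F\mapsto N=H^1(\Phi(F))$ is an equivalence between minimal bundles
and exact lattices in trim generic modules. If $D$ is the equation of
$\K\otimes_SN$, then
\[
c_2(F)=\dim D,\qquad \rk F=\sing D .
\]
The subsheaf $F(-kC)\subset F$ corresponds to $f^kN\subset N$.
\end{proposition}

\begin{proof}
\step1 Let $F$ be a trim bundle. By Serre duality,
$H^0(L_\mu\otimes F)=H^2(L_\mu\otimes F)=0$ for all $\mu$. By \eqref{e:fibre},
$\Phi(F)=N[-1]$, where $N$ is free over $S$ of rank $-\chi(F)=c_2(F)$.

The function $f$ is an eigenvector of $g$. By \eqref{e:left}, it maps
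$\cP\otimes F$ bijectively onto $\cP\otimes F(-C)$. This identifies
$\Phi(F(-C))\to\Phi(F)$ with the action of $f$ on $N[-1]$, up to a dilation of
the $S$-structure on the source. Hence $f$ is bijective on $\K\otimes_SN$ if
and only if $L_\mu\otimes F|_C$ has no cohomology for general $\mu$. The
bundles $L_\mu$ restrict to all line bundles of degree $0$ on each component of
$C$. So, by \cite{At}, this happens if and only if $F$ is minimal. In that case
$N$ is an exact lattice in a generic module.

\step2 Conversely, let $N$ be an exact lattice in a generic module $V$, and
$G=\Psi(N)$. We show that $G[-1]$ is a vector bundle if and only if $V$ is trim.
Let $G_z$ be the derived fibre of $G$ at $\pi(z)$. By
Theorem~\ref{t:inversion} and local duality on a smooth surface,
\[
H^{i-2}(G_z)\cong\Ext^i_A(\cP_z,N),\qquad
H^{-i}(G_z)^*\cong\Ext^i_A(N,\cP_z).
\]
Both groups vanish for $i<0$. Thus $G[-1]$ is a vector bundle if and only if
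\[
\Hom_A(\cP_z,N)=\Hom_A(N,\cP_z)=0\quad\text{for all }z.
\]
If $f(z)=0$, then $f$ kills $\cP_z$. Both groups vanish, because $f$ is
injective on $N$ and $N/fN$ is torsion. If $f(z)\neq0$, then $f$ is bijective
on $\cP_z$. By Proposition~\ref{p:lattices}~(ii), the two groups are then equal
to $\Hom(\K\otimes_S\cP_z,V)$ and $\Hom(V,\K\otimes_S\cP_z)$. By
Lemma~\ref{l:descent}, they vanish for all such $z$ exactly when $V$ is trim.

When $F=G[-1]$ is a vector bundle, \eqref{e:fibre} shows that its twists have
neither $H^0$ nor $H^2$. So $F$ is trim, and it is minimal by Step~1. The
equivalence now follows from Theorem~\ref{t:inversion}.

\step3 Let $C'=\{y=0\}$. As in Step~1, $\Phi(F|_{C'})=(N/yN)[-1]$. The bundle
$F|_{C'}$ is an iterated extension of $\rk F$ line bundles of degree $0$
\cite{At}. The Mellin transform of each of them is the pullback of its
Fourier--Mukai transform under $\C^*\to\Pic^0(C')=\C^*/p^\Z$. This is a
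skyscraper sheaf of length $1$, placed in degree $1$. By
Proposition~\ref{p:lattices}~(iii), $\rk F=\sing D$.
\end{proof}

\subsection{The GAGA theorem in dimension 2}

\begin{theorem}\label{t:gaga}
There is an equivalence $\Coh(H)/\Filt(H)\simeq\Eq/\Eq_0$, which takes a minimal
bundle $F$ to the equation $D$ of $\K\otimes_SH^1(\Phi(F))$. It induces a
bijection between meromorphic isomorphism classes of irreducible bundles and
isomorphism classes of irreducible non-elementary equations. For corresponding
classes, the rank is $\sing D$, and the minimum of $c_2$ is $\dim D$.
\end{theorem}

\begin{proof}
\step1 Every trim bundle $F$ is meromorphically isomorphic to a minimal one. We
use Langton's procedure \cite{Lan}. If $F$ is unstable on a component of $C$,
its restriction has a quotient bundle $Q$ of negative degree. The kernel $F'$
of $F\to Q$ is again a trim bundle, and
\[
c_2(F')=c_2(F)+\deg Q<c_2(F).
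\]
For a trim bundle, $c_2$ is the rank of an $S$-module, hence is non-negative.
So the process stops.

\step2 By Step~1 and Remark~\ref{r:trim}, $\Coh(H)/\Filt(H)$ is the category of
minimal bundles with the morphisms \eqref{e:mero}. By
Proposition~\ref{p:bundles} and Proposition~\ref{p:lattices}~(ii),
\[
\bigcup_k\Hom(F(-kC),F')=\bigcup_k\Hom_A(f^kN,N')
=\Hom_A(\K\otimes_SN,\K\otimes_SN').
\]
Thus $F\mapsto D$ is a fully faithful functor to the category of trim
equations. It is essentially surjective by Proposition~\ref{p:lattices}~(i) and
Proposition~\ref{p:bundles}. Remark~\ref{r:trim} identifies its target with
$\Eq/\Eq_0$, and gives the assertion about irreducible objects. The numerical
statements follow from Step~1 and Proposition~\ref{p:bundles}.
\end{proof}

\subsection{Applications and examples}

\begin{corollary}\label{c:local}
Let $H$ be resonant, and $\Sigma\subset E$ a finite set. An irreducible local
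system of rank $k$ on $E\backslash\Sigma$, with local monodromies $T_e$ not all
trivial, determines an irreducible bundle on $H$, unique up to meromorphic
isomorphism, with
\[
\rk F=\sum_{e\in\Sigma}\rk(T_e-1),\qquad c_2(F)=k .
\]
Non-isomorphic local systems give bundles which are not meromorphically
isomorphic.
\end{corollary}

\begin{proof}
By \cite{De}, the local system comes from a unique equation $D$ with regular
singularities. It is irreducible and non-elementary, and
$h_e=\dim\ker(T_e-1)$. Apply Theorem~\ref{t:gaga}.
\end{proof}

\begin{example}
The Lam\'e equation $u''=(\nu(\nu+1)\wp+b)u$ has one singular point, with
exponents $-\nu$ and $\nu+1$. For $\nu\notin\Z$ it is irreducible, because a
local system of rank $1$ on a once punctured torus has trivial local monodromy.
It gives an irreducible bundle of rank $2$ with $c_2=2$ on every resonant Hopf
surface.
\end{example}

\begin{example}
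Let $H$ be diagonal, and put
$\Theta_c(w)=\prod_{k\geq0}(1-c^kw)(1-c^{k+1}/w)$, so that
$\Theta_c(w/c)=-(w/c)\Theta_c(w)$. For $r\geq2$, choose
$a,b,u_1,\dots,u_r,v_1,\dots,v_r\in\C^*$ with
\[
q^r\prod u_i=p^r\prod v_i,\qquad u_i/v_j\notin p^\Z q^\Z .
\]
Define operators on $N=S$ by
\[
x\varphi=a\prod_i\Theta_q(\lambda/u_i)\cdot\varphi(\lambda/p),\qquad
y\varphi=b\prod_i\Theta_p(\lambda/v_i)\cdot\varphi(\lambda/q).
\]
They commute by the first condition, and $x$ is bijective on $N/yN$ by the
second. The equation has dimension $1$ and $r$ singularities, so it is
irreducible and not elementary. Hence $\Psi(N)[-1]$ is an irreducible bundle of
rank $r$ with $c_2=1$.
\end{example}

\begin{corollary}
For a resonant surface, the category $\Coh(H)/\Filt(H)$ depends only on the
isomorphism class of $E$; in particular, it does not depend on $\ell$. For a
diagonal surface, it depends only on the isomorphism class of the elliptic
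curve $E$ with the point $p$.
\end{corollary}

\begin{proof}
This holds for $\Eq/\Eq_0$ by definition.
\end{proof}

\begin{remark}
On a diagonal surface, the roles of $x$ and $y$ can be exchanged. So an
irreducible bundle has two algebraic descriptions: as a $p$-difference equation
on $\C^*/q^\Z$, and as a $q$-difference equation on $\C^*/p^\Z$. The passage
from one to the other, $\ker(y-1)\mapsto\ker(x-1)$, is a form of the monodromy
correspondence of \cite{Kr,Ra}. Theorem~\ref{t:gaga} realizes its two sides as
the same category of sheaves on a compact complex surface.
\end{remark}

\end{document}
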